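\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbf H}
\newcommand{\XX}{\mathbf X}
\newcommand{\GG}{\mathbf G}
\newcommand{\DD}{\mathbf D}
\newcommand{\cC}{\mathcal C}
\newcommand{\Lie}{\mathcal L}
\newcommand{\sph}{\mathring\gamma}
\newcommand{\sn}{\mathring\nabla}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Stability of nodeless boson stars under nonradial perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Boson stars are standing waves of the Einstein--Klein--Gordon equations for a complex scalar field. We prove that every spherically symmetric boson star without nodes is linearly stable under all nonradial perturbations: the conserved second variation of the energy controls the energy norm, modulo changes of coordinates. The self-interaction may be any nonnegative potential, and no restriction is placed on the amplitude or the compactness of the star. In particular, all growing modes are spherically symmetric up to gauge.
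\end{abstract}

\section{Introduction}

Let $\mathbf g$ be a Lorentzian metric on $\RR\times\RR^3$ and $\Psi$ a complex scalar field. In units where $8\pi$ times Newton's constant is one, the Einstein--Klein--Gordon equations are the Euler--Lagrange equations of the action
\begin{equation}\label{action}
\int\Big[\tfrac12R_{\mathbf g}-\mathbf g^{\alpha\beta}\partial_\alpha\overline\Psi\,\partial_\beta\Psi-F(|\Psi|^2)\Big]\,d\mathrm{vol}_{\mathbf g}.
\end{equation}
Our only hypothesis on the potential is
\begin{equation*}
F\in C^\infty([0,\infty)),\qquad F\ge0,\qquad F(0)=0,\qquad F'(0)=m^2>0.\tag{H}
\end{equation*}
A \emph{nodeless boson star} is a smooth solution of the form
\begin{equation}\label{star}
\mathbf g=-V^2dt^2+\gamma,\qquad \gamma=e^{2\sigma}|dx|^2,\qquad \Psi=e^{i\omega t}\phi,\qquad 0<\omega<m,
\end{equation}
where $V>0$, $\phi>0$ and $\sigma$ are radial functions on $\RR^3$. We impose the usual conditions at infinity: $\partial^j(V-1)$ and $\partial^j\sigma$ are $O(|x|^{-1-j})$ for all $j\ge0$, and $\phi$ decays exponentially with all its derivatives. We write $\Omega=\omega/V$ and $W(\phi)=F(\phi^2)$.

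These solutions were found numerically by Kaup \cite{K} and Ruffini--Bonazzola \cite{RB} for $F(y)=m^2y$, and an existence proof in that case is due to Bizo\'n--Wasserman \cite{BW}. Their stability under \emph{radial} perturbations was studied by Gleiser--Watkins \cite{GW} and Lee--Pang \cite{LP}, who found that it is lost at the maximum of the mass. Nonradial perturbations are harder, since they couple the scalar field to gravitational waves. The equations were derived by Kojima--Yoshida--Futamase \cite{KYF}. For particular stars, computations of quasinormal modes \cite{YEF,MPCC} and three-dimensional simulations (see the survey \cite{LiP}) indicate that no further instability occurs. We know of no published proof, for any potential. In the Newtonian limit, the positivity of the nonradial sectors is a theorem of Lenzmann \cite{L}. For fluid stars, see \cite{DI} on nonradial modes in general relativity, \cite{HL} on the radial theory, and \cite{LWZ} on the Newtonian problem.

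In this paper we settle the linear nonradial problem for all nodeless boson stars. Let $n$ be the future unit normal to the slices $\{t=\text{const}\}$. The Cauchy data of a linear perturbation of \eqref{star} form two triples,
$$u=(h,f,b),\qquad w=(k,\varpi,v).$$
Here $h$ and $k$ are the variations of the metric and of the second fundamental form of the slice, and
$$\delta\Psi=e^{i\omega t}(f+iv),\qquad \delta(n\Psi)=e^{i\omega t}\big(\varpi-\Omega v+i(b+\Omega f)\big).$$
The energy space is $\HH=\HH_+\times\HH_-$, with
$$\HH_+=\dot H^1\times H^1\times L^2,\qquad \HH_-=L^2\times L^2\times H^1,$$
where $\dot H^1$ is the completion of $C_c^\infty(\RR^3)$ in the Dirichlet norm. The infinitesimal diffeomorphism $X+\tau\partial_t$, with $X$ tangent to the slice, produces the data
\begin{equation}\label{gauge}
\begin{aligned}
u_X&=(\Lie_X\gamma,\ X\phi,\ \phi\,X\Omega),\\
w_\tau&=\big(V\nabla^2\tau+dV\otimes d\tau+d\tau\otimes dV,\ V\langle\nabla\tau,\nabla\phi\rangle,\ \omega\phi\tau\big).
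\end{aligned}
\end{equation}
We let $\GG=\GG_+\times\GG_-$ be the space of \emph{gauge modes}, that is, of pairs $(u_X,w_\tau)\in\HH$ with $X,\tau\in H^2_{\rm loc}(\RR^3)$. It contains the translations of the star. Data are called \emph{nonradial} if their average over $SO(3)$ is zero.

By a \emph{finite energy solution} we mean a smooth solution of the linearized equations with $(u,w)\in C^1(\RR;\HH)$, whose lapse and shift perturbations lie in $\dot H^1$ at each time. No gauge condition is imposed. (In harmonic gauge, for instance, such a solution arises from any smooth data which satisfy the linearized constraints and lie in $\HH$ together with their first derivatives.) The second variation of the energy in the frame rotating with the phase is a bounded quadratic form $E(u,w)$ on $\HH$, written out in Section~3. It is the canonical energy, in the terminology of \cite{HW}. Our result is the following.

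\begin{theorem}\label{main}
Assume {\rm(H)}, and let \eqref{star} be any nodeless boson star. There are constants $c,\Lambda>0$, depending only on the star, with the following properties.
\begin{description}
\item[(i)] All nonradial $(u,w)\in\HH$ which solve the linearized constraint equations satisfy
$$E(u,w)\ge c\,\dist_{\HH}\big((u,w),\GG\big)^2.$$
In particular $E(u,w)>0$ unless $(u,w)$ is a gauge mode.
\item[(ii)] All nonradial finite energy solutions satisfy
$$\sup_{t\in\RR}\ \dist_{\HH}\big((u,w)(t),\GG\big)\le\Lambda\,\|(u,w)(0)\|_{\HH}.$$
If a complex finite energy solution has the form $e^{\lambda t}(u_0,w_0)$ with $\operatorname{Re}\lambda>0$, then $(u_0,w_0)$ is spherically symmetric up to a gauge mode.
\end{description}
\end{theorem}

Radial stability is not assumed. The theorem says that the linear stability of a nodeless boson star is decided by the radial problem alone. It makes no assertion about decay or about the nonlinear equations.

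The strategy comes from the work of Alama--Gao \cite{AG} on two-component Ginzburg--Landau vortices, which builds on that of Mironescu \cite{M}. There the second variation is split into angular modes, and the decisive block is the one containing the translations, which is analyzed by means of the derivatives of the profiles. The dangerous direction translates the two components \emph{against} each other. Its cost is governed by the coupling coefficient multiplied by the derivatives of the two profiles, and the wrong sign leads to instability.

For a boson star the two components are $\log V$ and $\phi$, and the dangerous direction displaces the field relative to its gravitational well. Two new difficulties appear. First, the gravitational energy is indefinite before the constraints are imposed. We deal with this by treating the perturbed lapse as a free multiplier, and choosing it to solve a first-order equation. Second, the natural coupling coefficient need not have the good sign (Remark~\ref{sign}). We show that a different completion of squares produces a coefficient which is always positive, thanks to a monotonicity formula valid for every potential (Proposition~\ref{Bpos}).

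Several other tools are borrowed. The splitting of the canonical energy into kinetic and potential parts, and the use of maximal slices for the former, are as in Prabhu--Wald \cite{PW}. The gauge is that of Regge--Wheeler \cite{RW}, used in Hamiltonian form by Moncrief \cite{Mo}. Dividing each unknown by a profile of one sign is the Hardy decomposition used for systems in \cite{INSZ}.

Section~2 establishes the properties of the profiles that we need. In Section~3 we define $E$, prove that it is conserved, and decompose it in spherical harmonics. Section~4 shows that each block is nonnegative and identifies its kernel. Coercivity and Theorem~\ref{main} are proved in Section~5.

\subsection*{Boson stars as compact objects}

Boson stars serve as models of dark matter clumps and as horizonless alternatives to black holes \cite{LiP}. Besides the free field, (H) covers the repulsive potentials $F(y)=m^2y+\lambda y^2$ of Colpi--Shapiro--Wasserman \cite{CSW} and the solitonic potentials $F(y)=m^2y(1-y/y_0)^2$ of Friedberg--Lee--Pang \cite{FLP}. Solitonic stars can be compact enough to have stable circular light rays. It has been proposed that such trapping causes a nonlinear instability \cite{Ke,CHRS}, while the simulations of \cite{MSES} found none for spherical stars. Theorem~\ref{main} applies to these stars, and shows that at the linear level they have no nonradial instability at any angular frequency.

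\section{Properties of nodeless boson stars}

Write $\gamma=ds^2+r(s)^2\sph$, where $s$ is the distance to the origin and $\sph$ is the metric of the unit sphere. Primes on profiles denote $d/ds$, and $W_\phi$, $W_{\phi\phi}$ are derivatives in $\phi$. Set
$$g=\frac{V'}V,\quad \kappa=\frac{r'}r,\quad K=\Omega^2\phi^2,\quad G=\phi'^2,\quad p=K+G-W,\quad q=\frac1{r^2}-\kappa^2 .$$
Thus $p$ is the radial pressure, and $r^3q/2$ is the Hawking mass. The field equations are
\begin{equation}\label{ode}
\left.\begin{gathered}
2g\kappa=p+q,\qquad \kappa'=g\kappa-\kappa^2-K-G,\qquad g'=K-G-q-g^2,\\
\phi''+(g+2\kappa)\phi'=\tfrac12W_\phi-\Omega^2\phi .
\end{gathered}\right\}
\end{equation}
They imply
\begin{gather}
q'=\kappa(K+G+W-3q),\qquad p'=-2g(K+G)-4\kappa G,\label{pq}\\
g'+\kappa'=g\kappa-g^2-2G-r^{-2},\label{sum}\\
\frac{(Vr^2g)'}{Vr^2}=2K-W,\quad \frac{(Vr^2\kappa)'}{Vr^2}=\frac1{r^2}-W,\quad \frac{(Vr^2\phi')'}{Vr^2}=\frac{W_\phi}2-\Omega^2\phi.\label{divform}
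\end{gather}

\begin{lemma}\label{signs}
The functions $\kappa,q,p,g$ are positive on $(0,\infty)$. Moreover $g'(0)>0$, and $g\ge c\,r^{-2}$ for large $s$, with $c>0$.
\end{lemma}

\begin{proof}
We have $(r'/V)'=-(r/V)(K+G)<0$ and $r'/V\to1$ at infinity, so $\kappa>0$. By \eqref{pq} and (H), $(r^3q)'=r^3\kappa(K+G+W)>0$. Since $r^3q$ vanishes at the origin, $q>0$, and $q\ge c\,r^{-3}$ for large $s$.

As $p$ decays exponentially, the first equation in \eqref{ode} gives $g\ge c\,r^{-2}$ for large $s$. There $p'<0$ by \eqref{pq}, and hence $p>0$. If $p$ had a last zero $s_0>0$, then $2g\kappa=q>0$ at $s_0$, so $p'(s_0)<0$, which is absurd. Thus $p>0$, $g>0$ and $p'<0$ on $(0,\infty)$. Finally $2g'(0)=p(0)+q(0)>0$.
\end{proof}

\begin{prop}\label{monotone}
We have $\phi'<0$ on $(0,\infty)$.
\end{prop}

\begin{proof}
Suppose that $\phi'>0$ somewhere. Since $\phi'(0)=0$, $\phi>0$ and $\phi(\infty)=0$, there are $0\le s_1<s_2$ with $\phi'(s_1)=0$, $\phi(s_1)=\phi(s_2)=:\phi_1$, and $\phi>\phi_1$ on $(s_1,s_2)$. The function $\tilde p=G+\Omega^2(\phi^2-\phi_1^2)-W$ satisfies
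$$\tilde p\,'=-2g\Omega^2(\phi^2-\phi_1^2)-(2g+4\kappa)G<0\quad\text{on }(s_1,s_2).$$
This contradicts $\tilde p(s_2)-\tilde p(s_1)=G(s_2)\ge0$. Hence $\phi'\le0$.

Differentiating the last equation in \eqref{ode}, we find
\begin{equation}\label{dphi}
\phi'''+(g+2\kappa)\phi''+(g'+2\kappa')\phi'=\big(\tfrac12W_{\phi\phi}-\Omega^2\big)\phi'+2g\Omega^2\phi .
\end{equation}
A zero $s_0>0$ of $\phi'$ would be a maximum of $\phi'$. Then $\phi''(s_0)=0$, and \eqref{dphi} gives $\phi'''(s_0)>0$, a contradiction.
\end{proof}

The next result is the heart of the paper. The function $B$ will be the cost of displacing $\phi$ relative to $\log V$.

\begin{prop}\label{Bpos}
Define
\begin{equation}\label{defB}
P=K-q-g\kappa,\qquad D=g\kappa-g^2-P,\qquad B=GD-2g\Omega^2\phi\phi' .
\end{equation}
Then
\begin{gather}
P'=-3\kappa P-(\kappa-g)G-gK+2\Omega^2\phi\phi',\label{dP}\\
\Big(\frac{r^4}{V^2}D\Big)'=\frac{r^4}{V^2}\Big[4g(\kappa-g)^2-2\Omega^2\phi\phi'\Big].\label{dD}
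\end{gather}
Consequently $D>0$ and $B>0$ on $(0,\infty)$.
\end{prop}

\begin{proof}
By \eqref{ode} and \eqref{pq},
\begin{align*}
K'&=2\Omega^2\phi\phi'-2gK,\\
q'&=2\kappa(K+G-q-g\kappa),\\
(g\kappa)'&=\kappa(K-G-q)-g(\kappa^2+K+G).
\end{align*}
Subtracting the last two lines from the first gives \eqref{dP}. Next, \eqref{ode} shows that
\begin{equation}\label{gP}
g'=P-G+g(\kappa-g),\qquad\text{and so}\qquad D+G=2g(\kappa-g)-g' .
\end{equation}
Insert \eqref{gP}, \eqref{ode} and \eqref{dP} into $D'=(\kappa-2g)g'+g\kappa'-P'$. The terms containing $G$ and $K$ cancel, leaving
$$D'=(4\kappa-2g)P-2g^2(\kappa-g)-2\Omega^2\phi\phi'.$$
Since $P=g(\kappa-g)-D$, this reads
$$D'+(4\kappa-2g)D=4g(\kappa-g)^2-2\Omega^2\phi\phi',$$
which is \eqref{dD}. The right side is positive by Lemma~\ref{signs} and Proposition~\ref{monotone}, and $D$ is bounded at the origin. Therefore $D>0$, and then $B>0$.
\end{proof}

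In a Schwarzschild region of mass $M$ one would have $D=g(4\kappa-g)$, and $D>0$ would be Buchdahl's inequality $2M/r<8/9$ \cite{B}. Proposition~\ref{Bpos} may thus be read as a local bound on the compactness of the star.

\section{Decomposition of $E$}

We first recall the Hamiltonian form of \eqref{action}. Integrals with no indicated measure are over $\RR^3$ with the volume of $\gamma$. For the moment let $\gamma$ and $\phi>0$ be arbitrary fields. Write $\Psi=\phi e^{i(\omega t+\vartheta)}$, let $N$ and $\beta$ be the lapse and shift, and let $\varpi$ and $\nu$ stand for the normal derivatives of $\phi$ and $\omega t+\vartheta$. Put
\begin{align*}
\mathsf H&=\tfrac12\big(|k|^2-(\tr k)^2-R_\gamma\big)+\varpi^2+\phi^2\nu^2+|\nabla\phi|^2+\phi^2|\nabla\vartheta|^2+W(\phi),\\
\mathsf M&=2\varpi\,d\phi+2\phi^2\nu\,d\vartheta-\dv k+d\tr k,\\
\mathcal F&=\int\big(N\mathsf H-2\omega\phi^2\nu\big).
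\end{align*}
The field equations are obtained by varying all of these fields independently in
\begin{equation}\label{adm}
\int\Big\{\int\Big[\tfrac12\langle k-(\tr k)\gamma,\partial_t\gamma\rangle+2\varpi\partial_t\phi+2\phi^2\nu\,\partial_t\vartheta-\mathsf M(\beta)\Big]-\mathcal F\Big\}\,dt .
\end{equation}
The star has $N=V$, $\nu=\Omega$, and $k,\varpi,\vartheta,\beta=0$. It is a critical point of $\mathcal F$, and also of the static functional
$$\mathcal I(\gamma,N,\phi)=\int N\Big(-\tfrac12R_\gamma+|\nabla\phi|^2+W(\phi)-\frac{\omega^2\phi^2}{N^2}\Big).$$

From now on $\gamma$ and $\phi$ refer to the star. The variables of the introduction are $f=\delta\phi$, $b=\phi\,\delta\nu$ and $v=\phi\,\delta\vartheta$. The linearized constraints are
\begin{align*}
\cC_0(u)&:=-\tfrac12\delta R[h]+2\Omega\phi b+(W_\phi+2\Omega^2\phi)f+2\langle\nabla\phi,\nabla f\rangle-h(\nabla\phi,\nabla\phi)=0,\\
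\cC_1(w)&:=2\varpi\,d\phi+2\Omega(\phi\,dv-v\,d\phi)-\dv k+d\tr k=0 .
\end{align*}
By covariance, the modes \eqref{gauge} satisfy them.

The \emph{quadratic part} of $\mathcal F$ or $\mathcal I$ is the coefficient of $\varepsilon^2$ along a compactly supported deformation of the star. At a critical point it depends only on the tangent to the deformation. Let $J(h,a,f)$ be the quadratic part of $\mathcal I$ in the direction $(h,Va,f)$. We define $E$ as the quadratic part of $\mathcal F$ with $N=V$ held fixed. Completing the square in $\nu$,
\begin{equation}\label{FI}
\mathcal F=\mathcal I+\int N\Big[\phi^2\Big(\nu-\frac\omega N\Big)^2+\tfrac12\big(|k|^2-(\tr k)^2\big)+\varpi^2+\phi^2|\nabla\vartheta|^2\Big].
\end{equation}
Therefore $E(u,w)=U(u)+T(w)$, where
\begin{align*}
U(u)&=J(h,0,f)+\int Vb^2,\\
T(w)&=\int V\Big[\tfrac12\big(|k|^2-(\tr k)^2\big)+\varpi^2+\phi^2|\nabla(v/\phi)|^2\Big].
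\end{align*}
The equation for $\phi$ gives
\begin{equation}\label{phase}
\int V\phi^2|\nabla(v/\phi)|^2=\int V\Big[|\nabla v|^2+\big(F'(\phi^2)-\Omega^2\big)v^2\Big].
\end{equation}

After an integration by parts, $J$ contains only first derivatives. Among the terms quadratic in $(h,a)$, those with one derivative have coefficients $O(|x|^{-2})$, and those with none have coefficients $O(|x|^{-3})$. The terms coupling $(h,a)$ to $f$ have exponentially decaying coefficients. By Hardy's inequality, $J$ extends continuously to $\dot H^1\times\dot H^1\times H^1$, and $E$ to $\HH$. Likewise $\cC_0$ and $\cC_1$ are bounded from $\HH_\pm$ to the dual $\dot H^{-1}$ of $\dot H^1$. We denote by $\XX_\pm\subset\HH_\pm$ the closed subspaces of nonradial solutions of the constraints.

Since $\mathcal F$ is affine in $N$, allowing $\delta N=Va$ adds $\int Va\,\cC_0(u)$ to its quadratic part. Comparing with \eqref{FI}, we see that whenever $\cC_0(u)=0$,
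\begin{equation}\label{free}
U(u)=J(h,a,f)+\int V(b+\Omega\phi a)^2\qquad\text{for every }a\in\dot H^1 .
\end{equation}
The functional $\mathcal I$ is invariant under diffeomorphisms, so $(\Lie_X\gamma,X\log V,X\phi)$ lies in the kernel of $J$ for $X\in C_c^\infty$. As $X\Omega=-\Omega X\log V$, it follows from \eqref{free} that
\begin{equation}\label{inv}
U(u+u_X)=U(u)\qquad\text{if }\cC_0(u)=0\text{ and }X\in C_c^\infty .
\end{equation}

\begin{prop}\label{conserved}
The energy $E$ is constant along finite energy solutions.
\end{prop}

\begin{proof}
Set
$$\Sigma(w,u)=\int\Big[\tfrac12\langle k-(\tr k)\gamma,h\rangle+2\varpi f-v\,(2b+4\Omega f+\Omega\phi\tr h)\Big].$$
The linearized equations are the Euler--Lagrange equations of the quadratic part of \eqref{adm}, which is the time integral of
$$\Sigma(w,\partial_tu)-U(u)-T(w)-\int\big[\delta N\,\cC_0(u)+\cC_1(w)(\beta)\big].$$
They consist of the constraints and of
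\begin{align*}
\Sigma(\tilde w,\partial_tu)&=2T(w,\tilde w)+\int\cC_1(\tilde w)(\beta),\\
-\Sigma(\partial_tw,\tilde u)&=2U(u,\tilde u)+\int\delta N\,\cC_0(\tilde u),
\end{align*}
for all $\tilde u,\tilde w\in C_c^\infty$, where $T(\cdot,\cdot)$ and $U(\cdot,\cdot)$ are the associated bilinear forms. The first equation contains $\partial_th=2Vk+\Lie_\beta\gamma$, so $\partial_th\in L^2\cap\dot H^1$. By density we may therefore take $\tilde w=\partial_tw$ and $\tilde u=\partial_tu$. These satisfy the constraints, and adding the two equations gives $\frac d{dt}(T+U)=0$.
\end{proof}

We shall need two facts about gauge modes.

\begin{lemma}\label{gaugelemma}
{\rm(a)} The space $\GG$ is closed in $\HH$.

{\rm(b)} Let $u\in\XX_+$, and suppose that $(h,f)=(\Lie_X\gamma,X\phi)$ on $\RR^3\setminus\{0\}$ for a distributional vector field $X$. Then $u\in\GG_+$.
\end{lemma}

\begin{proof}
(a) For $\GG_-$ this follows from $\tau=v/(\omega\phi)$. On a ball centered at the origin, a Killing field with $X\phi=0$ is tangent to the spheres by Proposition~\ref{monotone}, so it is a rotation. Hence, by Korn's inequality, if $u_{X_j}$ converges in $\HH_+$ then $X_j$ converges in $H^1_{\rm loc}$ modulo rotations. The limit is in $H^2_{\rm loc}$ because $X\mapsto\Lie_X\gamma$ has injective symbol.

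(b) For the same reason $X\in H^2_{\rm loc}(\RR^3\setminus\{0\})$. The Ricci identity gives $|\nabla^2X|\le c_1(|X|+|\nabla h|)$ for $0<s\le1$. Apply Gronwall's lemma along rays, starting from $s=1$. Since $\int_s^1|\nabla h|\,ds$ is $O(s^{-1/2})$ in $L^2(S^2)$, so is $|X|+|\nabla X|$. Thus $X$ is of class $H^2$ on the punctured ball, and hence on the ball. Finally $\cC_0(u-u_X)=0$ forces $b=\phi X\Omega$.
\end{proof}

We now separate variables. Fix a real orthonormal basis of spherical harmonics. For an element $Y$ of degree $\ell\ge1$, let $\sn Y$ be its gradient on $S^2$, let $S$ be the rotation of $\sn Y$ by a right angle, and put
$$\mu=\ell(\ell+1)-2\ge0 .$$
Each $Y$ contributes a \emph{polar} and an \emph{axial} component to $u$. In the polar one, $f$ and $b$ are radial multiples of $Y$, and
\begin{equation}\label{polar}
h=2h_0Y\,ds^2+2h_1\,ds\,dY+2r^2\big(h_2Y\sph+h_3\sn^2Y\big).
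\end{equation}
In the axial one, $f=b=0$ and
\begin{equation}\label{axial}
h=2r^2y_1\,ds\,S^\flat+r^2y_2\,\Lie_S\sph ,\qquad S^\flat=\sph(S,\cdot).
\end{equation}
The coefficients depend only on $s$, and for $\ell=1$ we set $h_3=y_2=0$. The projections onto these components are weighted averages over $O(3)$. They preserve $\XX_+$ and $C_c^\infty(\RR^3\setminus\{0\})$. By Schur's lemma, distinct components are orthogonal both in $\HH_+$ and for $U$. On axial components $\cC_0$ vanishes identically, by parity.

Call a polar component in $\XX_+$ \emph{regular} if it is smooth, it vanishes near the origin, and outside a compact set it has $f=0$ and $h=z\gamma$ with $z=O(r^{-1})$, $|\nabla z|=O(r^{-2})$.

\begin{lemma}\label{dense}
Every polar component $u\in\XX_+$ is a limit in $\HH_+$ of regular ones with the same $Y$.
\end{lemma}

\begin{proof}
Since $\delta R[z\gamma]=-2\Delta_\gamma z-R_\gamma z$ and $R_\gamma=2(K+G+W)$,
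\begin{equation}\label{conf}
\cC_0(z\gamma,0,b)=\Delta_\gamma z+(K+W)z+2\Omega\phi b .
\end{equation}
As $K+W=O(\phi^2)$, the map $\mathcal Rz=\big(z\gamma,0,-(K+W)z/(2\Omega\phi)\big)$ is bounded from $\dot H^1$ to $\HH_+$, and $\cC_0\mathcal R=\Delta_\gamma$.

Choose $u_j\in C_c^\infty(\RR^3\setminus\{0\})$ of the same type as $u$, with $u_j\to u$. Let $z_j\in\dot H^1$ solve $\Delta_\gamma z_j=-\cC_0(u_j)$. Then $z_j\to0$ in $\dot H^1$, so $u_j+\mathcal Rz_j$ lies in $\XX_+$ and tends to $u$. Each $z_j$ is smooth, and has the required decay because its Laplacian has compact support.

It remains to cut off $z_j$ near the origin. Since $\ell\ge1$, we have $z_j(0)=0$. If $\chi_\varepsilon$ is a standard radial cutoff to $\{s<\varepsilon\}$, it follows that $\chi_\varepsilon z_j\to0$ in $H^2$ as $\varepsilon\to0$. Determine $b_\varepsilon$ from $\cC_0(\chi_\varepsilon z_j\gamma,0,b_\varepsilon)=0$. By \eqref{conf} this triple tends to zero in $\HH_+$, and subtracting it leaves a regular component.
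\end{proof}

For $X=\xi Y\partial_s+\psi\sn Y$, with $\xi$ and $\psi$ radial,
\begin{equation}\label{lie}
\Lie_X\gamma=2\xi'Y\,ds^2+2(\xi+r^2\psi')\,ds\,dY+2r^2\big(\kappa\xi Y\sph+\psi\sn^2Y\big).
\end{equation}
Subtracting $u_X$, with $\psi=h_3$ and $\xi=h_1-r^2h_3'$, brings \eqref{polar} to the \emph{reduced form}
\begin{equation}\label{reduced}
h=2Y\big(A\,ds^2+C\,r^2\sph\big).
\end{equation}
For a regular component this $X$ lies in $C_c^\infty(\RR^3\setminus\{0\})$, so $U$ is unchanged. When working with \eqref{reduced}, we write the scalar perturbations as $aY$ and $fY$, with $a$ and $f$ functions of $s$.

\begin{prop}\label{decomp}
Let $h$ be as in \eqref{reduced}, with $AY,CY,aY\in\dot H^1$ and $f\in C_c^\infty(0,\infty)$. Then
\begin{equation}\label{Jdec}
J(h,aY,fY)=Q^{(1)}+\mu\,Q^{(2)}-\int_0^\infty Z^2\,Vr^2ds,
\end{equation}
where
\begin{align*}
Z&=C'+a'+(g-\kappa)a-(g+\kappa)A+2\phi'f,\\
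Q^{(2)}&=\int_0^\infty\big[a^2+f^2-(A+a)(C+a)\big]V\,ds,\\
Q^{(1)}&=\int_0^\infty\big[(g^2+G)A^2-2A\,I_0+I_1+I_2+I_3\big]Vr^2ds,
\end{align*}
and
\begin{align*}
I_0&=ga'-g'a+\phi'f'-\phi''f-Ga+g\phi'f,\\
I_1&=\big(a'+(g-\kappa)a\big)^2-Ka^2,\\
I_2&=2\phi'fa'+4\big((g-\kappa)\phi'+\Omega^2\phi\big)af,\\
I_3&=f'^2+\big(\tfrac12W_{\phi\phi}-\Omega^2+2r^{-2}+4G\big)f^2 .
\end{align*}
\end{prop}

\begin{proof}
By Hardy's inequality both sides are continuous in $AY,CY,aY\in\dot H^1$. So we may assume $A,C,a\in C_c^\infty(0,\infty)$.

Consider a three-manifold foliated by surfaces $\Gamma$, with lapse $\alpha$, unit normal $e$, second fundamental form $\mathrm{II}$ and mean curvature $H=\tr\mathrm{II}$. Its scalar curvature is
\begin{equation}\label{scal}
R=R_\Gamma-2\alpha^{-1}\Delta_\Gamma\alpha-2e(H)-H^2-|\mathrm{II}|^2 .
\end{equation}
Apply this to $\alpha^2ds^2+\varrho^2\sph$, with $\alpha$ and $\varrho$ arbitrary positive functions, and integrate by parts. For lapse $N$ and amplitude $\Phi$, the density of $\mathcal I$ on $(0,\infty)\times S^2$ becomes
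\begin{multline*}
-N\alpha-\sn(N\alpha)\cdot\sn\log\varrho-\sn N\cdot\sn\alpha-\frac{2N_s\varrho\varrho_s+N\varrho_s^2}{\alpha}\\
+\frac{N\varrho^2\Phi_s^2}\alpha+N\alpha|\sn\Phi|^2+\alpha\varrho^2\Big(NW(\Phi)-\frac{\omega^2\Phi^2}N\Big).
\end{multline*}
Take $\alpha=e^{\varepsilon AY}$, $\varrho=re^{\varepsilon CY}$, $N=Ve^{\varepsilon aY}$ and $\Phi=\phi+\varepsilon fY$. Then $J=\int j\,Vr^2ds$, with
\begin{align*}
j={}&-\frac{(a+A)^2}{2r^2}+\frac{\mu+2}{r^2}\big(f^2-AC-aC-aA\big)-2a'C'-C'^2+f'^2\\
&+\tfrac12(G-2g\kappa-\kappa^2)(a-A+2C)^2+\big(\tfrac12W_{\phi\phi}-\Omega^2\big)f^2\\
&-2(a-A+2C)\big(\kappa a'+(g+\kappa)C'-\phi'f'\big)\\
&+\tfrac12W(a+A+2C)^2+W_\phi f(a+A+2C)\\
&-\tfrac12K(A-a+2C)^2-2\Omega^2\phi f(A-a+2C).
\end{align*}
Integrate by parts the five terms containing $CC'$, $Ca'$, $Cf'$, $aa'$ and $af'$, using \eqref{divform}, and substitute $2g\kappa+\kappa^2=r^{-2}+K+G-W$. The coefficients of $C^2$ and $Cf$ vanish, and those of $aC$ and $AC$ become $-\mu/r^2$. With $Z_0=Z-C'$, the function $j$ is replaced by
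\begin{align*}
&-C'^2-2C'Z_0+\frac\mu{r^2}\big(f^2-AC-aC-aA\big)-K(a-A)^2-\Big(\frac1{r^2}-W\Big)A^2\\
&+2A\Big[\kappa a'-\frac a{r^2}-\phi'f'+\big(\phi''+(g+2\kappa)\phi'\big)f\Big]\\
&-2\phi'fa'+4\Omega^2\phi af+f'^2+\Big(\tfrac12W_{\phi\phi}-\Omega^2+\frac2{r^2}\Big)f^2 .
\end{align*}
Now write $-C'^2-2C'Z_0=Z_0^2-Z^2$ and expand $Z_0^2$. The term with $\mu$ gives $\mu Q^{(2)}$. In the rest, the coefficient of $A^2$ is
$$(g+\kappa)^2-K-r^{-2}+W=g^2+G.$$
The coefficient of $A$ is $-2I_0$, because $\kappa^2-g^2+K-r^{-2}=g'+G$. The terms without $A$ add up to $I_1+I_2+I_3$.
\end{proof}

Neither $Q^{(1)}$ nor $Q^{(2)}$ depends on $\ell$. The form $Q^{(1)}$ governs the block $\ell=1$, which contains the translations.

\section{Positivity}

We start with the kinetic part, which needs no separation of variables. Let
$$\DD=\{\tau\in H^2_{\rm loc}(\RR^3):\ \partial\tau\in\dot H^1,\ \tau(0)=0\},\qquad\|\tau\|_\DD=\|\partial^2\tau\|_{L^2}.$$
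The flat Laplacian $\Delta$ is an isometry of $\DD$ onto $L^2$. Since $\partial\tau\in L^6$, Morrey's inequality gives
\begin{equation}\label{morrey}
|\tau(x)|\le c_1|x|^{1/2}\|\tau\|_\DD,\qquad \tau(x)=o(|x|^{1/2})\ \text{ as }|x|\to\infty .
\end{equation}
In particular $w_\tau\in\GG_-$ for $\tau\in\DD$.

\begin{prop}\label{kinetic}
There is $c>0$ such that $T(w)\ge c\,\dist(w,\GG_-)^2$ for all $w\in\XX_-$.
\end{prop}

\begin{proof}
The trace of the first entry of $w_\tau$ is
$$V^{-1}\dv(V^2\nabla\tau)=Ve^{-2\sigma}L\tau,\qquad L=\Delta+\partial(2\log V+\sigma)\cdot\partial .$$
The coefficient of the first-order term is $O(|x|^{-2})$, so $L:\DD\to L^2$ is a compact perturbation of $\Delta$. If $L\tau=0$, then $|x|\Delta\tau\in L^2$, and so $\Delta\tau\in\dot H^{-1}$, by two uses of Hardy's inequality. By Liouville's theorem, $\tau$ differs by a constant from an element of $\dot H^1$. Testing $\dv(V^2\nabla\tau)=0$ against that element gives $\tau=0$. Hence $L$ is an isomorphism. It commutes with rotations, so there is a nonradial $\tau\in\DD$ for which $w+w_\tau$ has $\tr k=0$.

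The first entry of $w_\tau$ equals $(2V)^{-1}\Lie_X\gamma$, with $X=V^2\nabla\tau\in\dot H^1$. It follows that
$$T(\tilde w,w_\tau)=\frac12\int\cC_1(\tilde w)(X)=0\qquad\text{for all }\tilde w\in\XX_- .$$
Thus $T(w+w_\tau)=T(w)$, and it suffices to show that $T(w)\ge c\|w\|^2$ when $\tr k=0$.

The terms in $k$ and $\varpi$ are then coercive. Since $v$ has mean zero on spheres, the angular derivatives on the left of \eqref{phase} bound $2\int Vv^2/r^2$. On the right of \eqref{phase}, the potential is bounded and tends to $m^2-\omega^2>0$. Together these two facts give control of $\|v\|_{H^1}^2$.
\end{proof}

We turn to $U$. Let $u$ be a regular polar component in reduced form. We use the freedom in \eqref{free} to remove the negative term in \eqref{Jdec}, by choosing
\begin{equation}\label{lapse}
a(s)=\frac{r(s)}{V(s)}\int_s^\infty\frac Vr\big(C'-(g+\kappa)A+2\phi'f\big)\,ds .
\end{equation}
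Then $Z=0$. Near the origin $a$ is a multiple of $r/V$, and at infinity $a=O(r^{-1})$ and $a'=O(r^{-2})$. Hence $aY\in\dot H^1$.

Since $g>0$ and $\phi'<0$, we may express each of the two scalar perturbations as a radial displacement of its own profile:
$$a=g\,\eta,\qquad f=\phi'\zeta .$$

\begin{lemma}\label{Q1}
With $B$ as in \eqref{defB},
$$Q^{(1)}=\int_0^\infty\Big\{\big[g(\eta'-A)-G(\eta-\zeta)\big]^2+G(\zeta'-A)^2+B(\eta-\zeta)^2\Big\}Vr^2ds .$$
\end{lemma}

\begin{proof}
We have $I_0=g\big[g\eta'-G(\eta-\zeta)\big]+G\zeta'$, so the terms containing $A$ agree on the two sides. It remains to compute $I_1$, $I_2$ and $I_3$.

By \eqref{gP}, $a'+(g-\kappa)a=g\eta'-G\eta+P\eta$. Therefore
$$I_1=(g\eta'-G\eta)^2+gP(\eta^2)'+(P^2-2PG-Kg^2)\eta^2 .$$
By \eqref{gP} and \eqref{dP},
$$\frac{(Vr^2gP)'}{Vr^2}=gP'+P(P-G+3g\kappa)=P^2-PG-Kg^2-g(\kappa-g)G+2g\Omega^2\phi\phi' .$$
The right side equals $P^2-2PG-Kg^2-B$, and so
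\begin{equation}\label{I1}
I_1=(g\eta'-G\eta)^2+B\eta^2+\frac{(Vr^2gP\eta^2)'}{Vr^2}.
\end{equation}
The function $P$ is bounded, and is $O(r^{-3})$ at infinity. By Lemma~\ref{signs}, $Vr^2gP\eta^2=Vr^2Pa^2/g$ is $O(s^3)$ at the origin and $O(r^{-1})$ at infinity. The last term in \eqref{I1} thus integrates to zero.

Next, the second identity in \eqref{gP} gives
\begin{equation}\label{I2}
\begin{aligned}
I_2&=2gG\zeta\eta'+\big[2G\big(g'-2g(\kappa-g)\big)+4g\Omega^2\phi\phi'\big]\eta\zeta\\
&=2gG\zeta\eta'-2(B+G^2)\eta\zeta .
\end{aligned}
\end{equation}

Finally, multiply \eqref{dphi} by $Vr^2\phi'\zeta^2$ and integrate by parts, recalling that $\zeta\in C_c^\infty(0,\infty)$. This yields
$$\int I_3\,Vr^2ds=\int\Big\{G\zeta'^2+\big[G(g'+2\kappa'+2r^{-2}+4G)-2g\Omega^2\phi\phi'\big]\zeta^2\Big\}Vr^2ds .$$
By \eqref{sum} and \eqref{gP}, $g'+2\kappa'+2r^{-2}+4G=D+G$. Hence
\begin{equation}\label{I3}
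\int I_3\,Vr^2ds=\int\big\{G\zeta'^2+(B+G^2)\zeta^2\big\}Vr^2ds .
\end{equation}
Adding \eqref{I1}, \eqref{I2} and \eqref{I3}, we obtain the integral of
$$\big[g\eta'-G(\eta-\zeta)\big]^2+G\zeta'^2+B(\eta-\zeta)^2,$$
as required.
\end{proof}

\begin{remark}\label{sign}\rm
One more integration by parts turns the integrand of Lemma~\ref{Q1} into
$$g^2(\eta'-A)^2+G\big(\zeta'-A-g(\eta-\zeta)\big)^2+B_0(\eta-\zeta)^2,$$
with $B_0=-g\phi'\,(4\Omega^2\phi-W_\phi+4g\phi')$. This is the direct analogue of the expression in \cite{AG}: a coupling coefficient multiplied by the derivatives of the two profiles. But $B_0<0$ for large $s$ whenever $2\omega^2<m^2$, so positivity cannot be read off from this form.
\end{remark}

\begin{lemma}\label{Q2}
With $a$ given by \eqref{lapse} and $\chi=(C+a)/(g+\kappa)$,
$$Q^{(2)}=\int_0^\infty\Big\{(a-g\chi)^2+(f-\phi'\chi)^2+\frac{\chi^2}{2r^2}\Big\}V\,ds .$$
\end{lemma}

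\begin{proof}
The equation $Z=0$ says that $(g+\kappa)(A+a)=(C+a)'+2ga+2\phi'f$. Hence
$$a^2+f^2-(A+a)(C+a)=(a-g\chi)^2+(f-\phi'\chi)^2-(g^2+G)\chi^2-\frac{[(C+a)^2]'}{2(g+\kappa)} .$$
By \eqref{sum},
$$\Big(\frac V{g+\kappa}\Big)'=\frac{V\,(2g^2+2G+r^{-2})}{(g+\kappa)^2}.$$
Since $(C+a)^2/(g+\kappa)$ tends to zero at both ends, an integration by parts gives the result.
\end{proof}

\begin{prop}\label{nonneg}
For all $u\in\XX_+$ we have $U(u)\ge0$. If $U(u)=0$, then $u\in\GG_+$.
\end{prop}

\begin{proof}
By orthogonality and Lemma~\ref{gaugelemma}(a), it is enough to treat one component. For the second assertion, by Lemma~\ref{gaugelemma}(b), we need only find $X$ as a distribution on $\RR^3\setminus\{0\}$.

\smallskip
\emph{Axial components.} First let $h$ in \eqref{axial} lie in $C_c^\infty(\RR^3\setminus\{0\})$. Subtracting $u_X$ with $X=y_2S$ leaves $2r^2y\,ds\,S^\flat$, where $y=y_1-y_2'$. This tensor is tangent to the family
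$$ds^2+r^2\sph_{ij}(d\theta^i+\varepsilon yS^ids)(d\theta^j+\varepsilon yS^jds).$$
The volume form and $|\nabla\phi|^2$ do not depend on $\varepsilon$. Since $S$ is divergence free, the only term of \eqref{scal} which does is $|\mathrm{II}|^2=2\kappa^2+\frac14\varepsilon^2y^2|\Lie_S\sph|^2_{\sph}$. Therefore
$$U(u)=\frac18\,\|\Lie_S\sph\|^2_{L^2(S^2)}\int_0^\infty y^2\,Vr^2ds .$$
By density, $U\ge0$ on every axial component. If $\ell\ge2$, then $\Lie_S\sph\ne0$, so $U(u)=0$ forces $y=0$ and we take $X=y_2S$. If $\ell=1$, then $h=\Lie_X\gamma$ with $X=(\int_1^sy_1)\,S$.

\smallskip
\emph{Polar components.} For a regular component, \eqref{inv}, \eqref{free}, Proposition~\ref{decomp} and the choice \eqref{lapse} give
\begin{equation}\label{lower}
U(u)\ge Q^{(1)}+\mu\,Q^{(2)} .
\end{equation}
Both terms are nonnegative, by Lemmas~\ref{Q1} and \ref{Q2} and Proposition~\ref{Bpos}. By Lemma~\ref{dense}, $U\ge0$ on every polar component.

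Suppose now that $U(u)=0$, and take regular $u_j\to u$. The reduced profiles $(A_j,C_j,f_j)$ converge, as distributions on $(0,\infty)$, to the reduced profiles $(A,C,f)$ of $u$. Since $U(u_j)\to0$, the right side of \eqref{lower} tends to zero.

If $\ell\ge2$, Lemma~\ref{Q2} shows that $\chi_j$, $a_j$ and $f_j$ tend to zero in $L^2_{\rm loc}(0,\infty)$. So does $C_j=(g+\kappa)\chi_j-a_j$. The equation $Z=0$ then gives $A_j\to0$ in distributions. Hence $A=C=f=0$.

If $\ell=1$, Lemma~\ref{Q1} shows that $\eta_j-\zeta_j$ and $\zeta_j'-A_j$ tend to zero in $L^2_{\rm loc}(0,\infty)$, because $B$ and $G$ are positive. Thus $A=\zeta'$ and $a_j\to g\zeta$, where $\zeta=f/\phi'$. Passing to the limit in $Z=0$ and using \eqref{sum}, we get
$$C'=\kappa\zeta'+(g\kappa-g^2-g'-2G)\zeta=(\kappa\zeta)'+\zeta/r^2 .$$
Take $\xi=\zeta$ and $\psi=\kappa\zeta-C$ in \eqref{lie}. Then $\xi+r^2\psi'=0$, and $\sn^2Y=-Y\sph$. So $\Lie_X\gamma$ is the tensor \eqref{reduced}, and $X\phi=fY$.
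\end{proof}

\section{Stability}

It remains to pass from positivity to a bound which is uniform in $\ell$. We do this by compactness.

\begin{prop}\label{coercive}
There is $c>0$ such that $U(u)\ge c\,\dist(u,\GG_+)^2$ for all $u\in\XX_+$.
\end{prop}

\begin{proof}
Put $\bar h=e^{-2\sigma}h$. In this proof, traces and divergences of $\bar h$ are Euclidean, and we give $\HH_+$ the equivalent Hilbert norm
$$\|u\|^2=\int\big(|\partial\bar h|^2+|\partial f|^2+f^2+b^2\big)\,dx .$$
The usual second variation formula for the total scalar curvature gives
\begin{equation}\label{garding}
\begin{aligned}
U(u)={}&\frac18\int Ve^\sigma\Big(|\partial\bar h|^2-2|\dv\bar h|^2+2\dv\bar h\cdot\partial\tr\bar h-|\partial\tr\bar h|^2\Big)dx\\
&+\int V\big(|\nabla f|^2+(m^2-\omega^2)f^2+b^2\big)+U_0(u).
\end{aligned}
\end{equation}
Here $U_0$ consists of terms $O(|x|^{-2})\,h\,\partial h$, $O(|x|^{-3})\,h^2$ and $O(|x|^{-1})f^2$, and of terms $hf$ and $h\,\partial f$ with exponentially decaying coefficients. All coefficients are bounded. By Hardy's inequality and Rellich's theorem, $U_0(u_j)\to0$ whenever $u_j\rightharpoonup0$.

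Let $\mathbf N=\{u\in\XX_+:U(u)=0\}$. By Proposition~\ref{nonneg}, this is the kernel of the bilinear form $U$ on $\XX_+$, and $\mathbf N\subset\GG_+$. So it suffices to prove that $U\ge c\|\cdot\|^2$ on the orthogonal complement of $\mathbf N$ in $\XX_+$. Suppose instead that $u_j\perp\mathbf N$, $\|u_j\|=1$ and $U(u_j)\to0$. A nonnegative bounded form is weakly lower semicontinuous, so every weak limit point lies in $\mathbf N$ and is orthogonal to it. Hence $u_j\rightharpoonup0$.

Let $X_j\in\DD^3$ solve $\Delta X_j=\dv\bar h_j$. These vector fields are nonradial, and $X_j\rightharpoonup0$ in $\DD^3$. For any $X\in\DD^3$,
$$e^{-2\sigma}(\Lie_X\gamma)_{il}=\partial_iX^l+\partial_lX^i+2(X\sigma)\delta_{il}.$$
By \eqref{morrey}, Hardy's inequality and the decay of $\sigma$ and $\phi$, the map $X\mapsto(X\sigma,X\phi,\phi X\Omega)$ is compact from $\DD^3$ to $\dot H^1\times H^1\times L^2$. Also by \eqref{morrey}, cutting off $X$ at a large radius and mollifying approximates $u_X$ in $\HH_+$. So \eqref{inv} gives $u_{X_j}\in\mathbf N$. Using Plancherel's theorem, we conclude that
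$$0=\langle u_j,u_{X_j}\rangle=2\int\dv\bar h_j\cdot\Delta X_j\,dx+o(1)=2\|\dv\bar h_j\|_{L^2}^2+o(1).$$

Next we use the constraint. Up to a compact operator from $\HH_+$ to $\dot H^{-1}$,
$$-2e^{2\sigma}\cC_0(u)=\dv\dv\bar h-\Delta\tr\bar h .$$
Indeed, the omitted terms are $O(|x|^{-2})\partial h$, $O(|x|^{-3})h$, and exponentially decaying multiples of $f$, $\partial f$ and $b$. Since $\cC_0(u_j)=0$ and $\dv\bar h_j\to0$ in $L^2$, it follows that $\partial\tr\bar h_j\to0$ in $L^2$.

Now \eqref{garding} gives $U(u_j)\ge c\|u_j\|^2-o(1)$ for some $c>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Part (i) follows from Propositions~\ref{kinetic} and \ref{coercive}, together with the fact that $\GG$ is closed. For (ii), combine (i) with Proposition~\ref{conserved} and the boundedness of $E$:
$$c\,\dist\big((u,w)(t),\GG\big)^2\le E\big((u,w)(t)\big)=E\big((u,w)(0)\big)\le c_1\|(u,w)(0)\|_\HH^2 .$$
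Finally, let $e^{\lambda t}(u_0,w_0)$ be a finite energy solution with $\operatorname{Re}\lambda>0$. Subtracting its average over $SO(3)$ leaves a nonradial solution $e^{\lambda t}(u_1,w_1)$. Apply the bound to its real and imaginary parts. The distance from $(u_1,w_1)$ to the complexification of $\GG$, multiplied by $e^{t\operatorname{Re}\lambda}$, stays bounded. That distance is therefore zero, and $(u_1,w_1)$ is a gauge mode.
\end{proof}

We close by noting where the hypotheses entered. The sign of $F$ was used only in Lemma~\ref{signs}, to make the Hawking mass positive and increasing. The theorem thus holds for potentials of either sign, provided the energy density $K+G+W$ of the star is positive. The absence of nodes was used in an essential way, both for the positivity of \eqref{phase} and for the monotonicity of $\phi$, and the method gives no information on excited stars.

\end{document}
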